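\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\Hd}{H_{\mathrm{def}}}
\newcommand{\Cd}{C_{\mathrm{def}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}

\begin{document}
\title{Rigidity of Lie brackets and the cohomology of the source fibers}
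\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For source-proper Lie groupoids, we extend the van Est theorem for representations up to homotopy to all degrees and determine exactly when the second deformation cohomology of the Lie algebroid vanishes. We prove that this vanishing implies rigidity. The Lie algebroid of a compact groupoid with simply connected source fibers is either rigid or a limit of non-integrable Lie algebroids.
\end{abstract}

\tableofcontents

\section{Introduction}

The rigidity of a compact semisimple Lie algebra $\fg$ is proved in two steps. Averaging and the van Est theorem give $H^2(\fg,\fg)=0$, and the implicit function theorem then shows that nearby brackets are isomorphic to the given one. Crainic and Moerdijk \cite{CM} conjectured a version of the first step for Lie algebroids, and Arias Abad and Sch\"atz \cite{AS} proved it: if $A$ is the Lie algebroid of a proper Lie groupoid $G$ with $2$-connected source fibers, then the deformation cohomology $\Hd^2(A)$ vanishes. They deduced this from a van Est theorem for representations up to homotopy, valid in a range of degrees set by the connectivity of the fibers.

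Our aim is to find the exact condition that replaces $2$-connectedness, and to carry out the second step. Write $P_x$ for the source fiber at $x$, and $G_x$, $\fg_x$ for the isotropy group and its Lie algebra. When the source map is proper, the spaces $H^q(P_x)$ form a representation $\cH^q$ of $G$. We show that
\[
H^n(A,\Psi(E))\cong\bigoplus_{q\geq0}H^{n-q}(G,\cH^q\otimes E)
\]
for every representation up to homotopy $E$ and every $n$, where $\Psi$ is the differentiation functor. This computes $\Hd(A)$ in all degrees. For any proper groupoid whose source fibers are connected and have $H^1=0$, we prove that $\Hd^2(A)=0$ as soon as
\begin{equation}\label{eq:cond}
(H^2(P_x)\otimes\fg_x)^{G_x}=0
\end{equation}
on a dense set of points. This contains the theorem of \cite{AS}, and it puts no restriction on $H^2(P_x)$ when the generic isotropy algebra is semisimple or zero. For source-proper groupoids we obtain a necessary and sufficient condition, with no assumption on the topology of the fibers. For groupoids that are only proper, our condition is only shown to be sufficient.

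The main result is nonlinear. \emph{If $G$ is compact and $\Hd^2(A)=0$, then every Lie algebroid structure sufficiently close to that of $A$ is isomorphic to it.} The same is true around compact invariant subsets of source-proper groupoids, and this gives a linearization theorem around compact leaves. If $G$ is compact with simply connected source fibers, we prove the converse in a strong form: when $\Hd^2(A)\neq0$, there are non-integrable structures arbitrarily close to $A$. An example shows that the converse is false for general compact groupoids.

The van Est theorem for Lie groupoids is due to Crainic \cite{Cr}, who also described the first degree beyond the connectivity range by means of periods. Other proofs of the conjecture were given in \cite{CD,CMS}, and a van Est theorem for higher groupoids in \cite{CdH}. All of these assume connectivity of the fibers. On the nonlinear side, the Moser argument of \cite{CM} needs cohomological vanishing along the whole deformation, smoothly in the parameter, and the rigidity theorem of \cite{CMS} concerns deformations of the groupoid. Neither applies directly to a nearby bracket, which is not known in advance to be integrable. Rigidity was known for compact Hausdorff foliations whose generic leaf has $H^1=0$, by work of Epstein--Rosenberg \cite{ER}, Hamilton \cite{Ham2} and del Hoyo--Fernandes \cite{dHF}. Linearization at fixed points with compact semisimple isotropy is due to Monnier and Zung \cite{MZ}.

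The closest model for our proof is M\u{a}rcu\c{t}'s rigidity theorem for Poisson structures \cite{Ma}, which builds on Conn's work \cite{Conn}. From it we take the Nash--Moser scheme and the use of Hodge theory on the source fibers; see also \cite{Wa} for a general framework. The new difficulty is that the fibers may have cohomology in the relevant degrees. Hodge theory then leaves a residual complex whose differential is the anchor, which has nonconstant rank. We have to divide by it with a bounded loss of derivatives.

Section \S\ref{s:prelim} fixes the notation and recalls what we use from \cite{AS}. In Section \S\ref{s:vanest} we prove the van Est theorem (Theorem \ref{t:vanest}) and the vanishing theorem for proper groupoids (Theorem \ref{t:proper}). Section \S\ref{s:rigid} starts with the division problem and the exact vanishing criterion (Theorem \ref{t:criterion}). The rigidity theorem is Theorem \ref{t:rigid}, and its converse is Theorem \ref{t:converse}.

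\section{Preliminaries}\label{s:prelim}

Throughout, $G$ is a Hausdorff Lie groupoid over $M$ with source $s$, target $t$ and Lie algebroid $A$. It is \emph{proper} if $(s,t)$ is a proper map, and \emph{source-proper} if $s$ is. Cohomology of manifolds has real coefficients. The group $G_x$ acts on $P_x=s^{-1}(x)$, on $\fg_x$, and on the normal space $N_x=T_xM/\rho(A_x)$, where $\rho$ is the anchor. A point $x$ is \emph{principal} if $G_x$ acts trivially on $N_x$. A subset of $M$ is \emph{saturated} if it is a union of orbits.

We use the description of the deformation complex by derivations \cite{CM}. Thus $\Cd^n(A)$ is the space of derivations of degree $n-1$ of $\Omega(A)=\Gamma(\Lambda A^*)$. It is the space of sections of a vector bundle over $M$, and the graded commutator is a first order bidifferential operator. Lie algebroid structures on the vector bundle $A$ are the elements $m'\in\Cd^2(A)$ with $[m',m']=0$. The given structure is denoted by $m$, and the differential is $\delta=[m,\cdot]$. Automorphisms of the vector bundle, covering arbitrary diffeomorphisms, act on cochains by pull-back. A compactly supported $D\in\Cd^1(A)$ generates a flow of such automorphisms, with
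\[
\frac{d}{d\lambda}(\Phi_D^\lambda)^*u=(\Phi_D^\lambda)^*[D,u].
\]

\begin{definition}
A Lie algebroid over a compact manifold is rigid if all Lie algebroid structures in some $C^\infty$-neighborhood of $m$ are isomorphic to $m$.
\end{definition}

Representations up to homotopy are unital and concentrated in finitely many degrees. The complex of normalized cochains is $\hat C(G,E)$. We need the following results, numbered as in the arXiv version of \cite{AS}.

\begin{enumerate}
\item[(F1)] There are a differentiation functor $\Psi$ and a chain map $\Psi:\hat C(G,E)\to\Omega(A,\Psi(E))$, natural in $E$ and in $G$. Quasi-isomorphisms induce isomorphisms in cohomology on both sides. Moreover $\Psi(\Ad)=\ad$ and $H(A,\ad)\cong\Hd(A)$, where $\Ad=A\oplus TM$ lives in degrees $0$ and $1$ (\cite[\S2, Theorem 3.14, Remark 3.15, Proposition 4.10]{AS} and \cite{AC1}).
\item[(F2)] Let $G_k$ be the manifold of composable $k$-tuples, let $G^{(k)}$ be the groupoid of the submersion $G_{k+1}\to G_k$ that forgets the first arrow, and let $A^{(k)}$ be its Lie algebroid. The $G^{(k)}$, $k\geq0$, form a semisimplicial groupoid over $G$. For every $E$, pulled back to each $G^{(k)}$, the sequences
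\begin{gather*}
0\to\hat C(G,E)\to\hat C(G^{(0)},E)\to\hat C(G^{(1)},E)\to\cdots,\\
0\to\Omega(A,\Psi(E))\to\Omega(A^{(0)},\Psi(E))\to\Omega(A^{(1)},\Psi(E))\to\cdots
\end{gather*}
are exact \cite[Lemmas 4.4 and 4.6]{AS}.
\item[(F3)] Every representation up to homotopy of $G^{(k)}$ has a quasi-isomorphism to the pull-back of a complex of vector bundles on $G_k$ \cite[Lemma 4.2 and its proof]{AS}.
\end{enumerate}

Suppose now that $G$ is proper. By Zung's theorem \cite{Zu,CS}, through each point $x$ there is a \emph{slice}. This is a submanifold $V$, transverse to the orbits and identified with the vector space $N_x$, such that $G|_V\cong K\ltimes V$ with $K=G_x$ compact. We give $V$ an invariant inner product. The saturation $U$ of $V$ is open. Put
\[
Q=s^{-1}(V),\qquad F=\ker(ds)\subset TQ.
\]
Right multiplication by $G|_V$ defines a free action of $K$ on $Q$, for which $t:Q\to U$ is the quotient map and $s:Q\to V$ is equivariant. Right translation identifies $F$ with $t^*A$, and $\Omega(A|_U)$ with the invariant leafwise forms $\Omega(F)^K$. The principal points of $G$ in $V$ are the points on principal $K$-orbits, so they are dense. Slices also provide invariant partitions of unity subordinate to any saturated open cover.

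\begin{lemma}\label{l:local}
Let $G$ be proper. If $\Hd^n(A|_{U_i})=0$ for the members of a saturated open cover of $M$, then $\Hd^n(A|_U)=0$ for every saturated open set $U$.
\end{lemma}

\begin{proof}
The operator $\delta$ commutes with multiplication by invariant functions. After repeating members of the cover, choose invariant functions $\varphi_i,\psi_i$ on $M$ with the following properties: their supports lie in $U\cap U_i$ and are locally finite in $U$, $\sum\varphi_i=1$ on $U$, and $\psi_i\varphi_i=\varphi_i$. If $c$ is a cocycle on $U$, then $\varphi_ic=\delta b_i$ on $U_i$, and $c=\delta\sum\psi_ib_i$.
\end{proof}

In particular, using the cover $\{M\}$, the vanishing of $\Hd^n(A)$ passes to all saturated open sets.

\section{The van Est theorem and deformation cohomology}\label{s:vanest}

\subsection{An isomorphism in all degrees}

Let $G$ be source-proper. Then $s$ is a locally trivial fibration, and the spaces $\cH^q_x=H^q(P_x)$ form a vector bundle. An arrow $g:x\to y$ acts on it by pull-back along the right translation $P_y\to P_x$.

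A metric on $A$ induces right invariant metrics on the source fibers. For $c\in\cH^q_x$, let $\theta_q(c)\in\Lambda^qA_x^*$ be the value at the unit $1_x$ of the harmonic representative of $c$. The dimension of the space of harmonic forms is locally constant, so this defines a smooth form
\[
\theta_q\in\Omega^q(A,(\cH^q)^*).
\]
Right translations preserve harmonic forms. Hence the right invariant extension of $\theta_q$ to $P_x$, evaluated on $c$, is the harmonic representative of $c$. In particular $\theta_q$ is closed.

If $E$ has structure maps $F_k$, then $\cH^q\otimes E$ is the representation up to homotopy with structure maps $(g_1\cdots g_k)\otimes F_k(g_1,\dots,g_k)$. The $F_k$ with $k>1$ vanish when an argument is a unit, so the Leibniz rule gives $\Psi(\cH^q\otimes E)=\cH^q\otimes\Psi(E)$. Contracting the factors $(\cH^q)^*$ and $\cH^q$, we obtain a chain map
\[
\Theta:\bigoplus_{q}\hat C(G,\cH^q\otimes E)[-q]\longrightarrow\Omega(A,\Psi(E)),\qquad
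\Theta(\eta)=\langle\theta_q\wedge\Psi(\eta)\rangle .
\]
When the source fibers are connected, its component $q=0$ is the van Est map.

\begin{theorem}\label{t:vanest}
Let $G$ be a source-proper Lie groupoid and $E$ a representation up to homotopy of $G$. For every $n$, the map $\Theta$ induces an isomorphism
\[
\bigoplus_{q\geq0}H^{n-q}(G,\cH^q\otimes E)\cong H^n(A,\Psi(E)).
\]
\end{theorem}

\begin{proof}
We follow the double complex argument of \cite[Theorem 4.7]{AS}. Pull back $\cH^q$, $\theta_q$ and $E$ to $G^{(k)}$, and define $\Theta$ there by the same formula. By (F1), these maps form a morphism between the resolutions in (F2). Both double complexes are bounded below in each direction. It is therefore enough to show that $\Theta$ is a quasi-isomorphism for each $G^{(k)}$.

The submersion $\pi:G_{k+1}\to G_k$ is a pull-back of $s$, and $A^{(k)}=\ker(d\pi)$. The pull-back of $\cH^q$ is $\pi^*\mathcal W^q$, where $\mathcal W^q$ is the cohomology bundle of the fibers of $\pi$, and $\theta_q$ assigns to a class its harmonic representative. The map $\Theta$ is natural in $E$, so by (F3) we may assume that $E$ is pulled back from a complex of vector bundles on $G_k$. Filtering by degree, we may assume that $E=\pi^*E_0$ for a single vector bundle $E_0$.

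A section of $\pi$ contracts $\hat C(G^{(k)},\pi^*(\mathcal W^q\otimes E_0))$ onto the space $\Gamma(\mathcal W^q\otimes E_0)$ in degree zero. On this space, $\Theta$ is the inclusion of the fiberwise harmonic forms into $\Omega^q(\ker(d\pi),\pi^*E_0)$. Hodge theory on the compact fibers shows that the sum of these inclusions is a quasi-isomorphism.
\end{proof}

For a proper groupoid, $H^k(G,E)$ vanishes outside the interval of degrees in which $E$ is concentrated \cite[Theorem 3.35]{AC2}. Together with (F1), this gives:

\begin{corollary}
If $G$ is source-proper, then for every $n$
\[
\Hd^n(A)\cong H^0(G,\cH^n\otimes\Ad)\oplus H^1(G,\cH^{n-1}\otimes\Ad).
\]
\end{corollary}

\subsection{The deformation complex on a slice}

For the estimates, and for groupoids that are only proper, we need a more explicit description. Fix a slice, with $K,V,U,Q,F$ as in Section \S\ref{s:prelim}, and let $\fk$ be the Lie algebra of $K$. The infinitesimal action defines
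\[
\varrho:\Omega(F)\otimes\fk\to\Omega(F)\otimes V,\qquad\varrho(\omega\otimes\xi)_q=\omega_q\otimes\xi\cdot s(q).
\]
This map commutes with $K$ and with the leafwise differential $d$. Let $\mathcal C$ be its cone on invariant forms:
\[
\mathcal C^n=(\Omega^n(F)\otimes\fk)^K\oplus(\Omega^{n-1}(F)\otimes V)^K,\qquad(a,b)\mapsto(-da,\varrho a+db).
\]

\begin{proposition}\label{p:cone}
If $G$ is proper, then $\Cd(A|_U)$ is homotopy equivalent to $\mathcal C$. The equivalences and homotopies are differential operators on $U$, linear over invariant functions.
\end{proposition}

\begin{proof}
Let $\mathcal D^n$ be the space of $K$-invariant derivations of degree $n-1$ of $\Omega(F)$, with differential $[d,\cdot]$. Restricting derivations to $\Omega(F)^K$ gives a sequence
\[
0\to(\Omega^{n-1}(F)\otimes\fk)^K\xrightarrow{\ j\ }\mathcal D^n\to\Cd^n(A|_U)\to0,\qquad j(\omega\otimes\xi)=\omega L_\xi .
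\]
It is exact, because in a local trivialization of $Q\to U$ a derivation is determined by its values on $\Omega(A)$ and on $C^\infty(K)$, and these can be prescribed independently. Since $L_\xi$ commutes with $d$, it is a sequence of complexes. Thus $\mathrm{Cone}(j)\to\Cd(A|_U)$ is surjective, and its kernel is the cone of an identity map, which is contractible.

Next, apply derivations to the components of $s:Q\to V$. This defines a surjection
\[
\sigma:\mathcal D^n\to(\Omega^{n-1}(F)\otimes V)^K,\qquad\sigma(D)=D(s).
\]
It is a chain map because $s$ is constant on the leaves, and $\sigma j=\varrho$. An element of $\ker\sigma$ differentiates functions only along $F$. So it has a unique Fr\"olicher--Nijenhuis decomposition $\iota_a+[d,\iota_b]$, where $a,b$ are invariant $F$-valued leafwise forms and $b$ is determined by the action on functions. Sending this element to $\iota_b$ contracts $\ker\sigma$. Hence $\mathrm{Cone}(j)\to\mathrm{Cone}(\varrho)=\mathcal C$ is also a surjection with contractible kernel.

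Both surjections, and both contractions, come from maps of vector bundles over $U$. For such a surjection $\pi$, choose a vector bundle splitting $l$ and let $\kappa$ be the contraction of the kernel. Writing $\delta$ for the differentials, $l'=l-\kappa(\delta l-l\delta)$ is a chain map that splits $\pi$, and $\kappa(1-l'\pi)$ is a homotopy between $l'\pi$ and the identity. These operators have the required form.
\end{proof}

For a finite dimensional representation $W$ of $K$, we consider the operator
\[
\varrho_W:C^\infty(V,W\otimes\fk)^K\to C^\infty(V,W\otimes V)^K,\qquad(\varrho_Wf)(v)=f(v)\cdot v,
\]
where $(w\otimes\xi)\cdot v=w\otimes\xi v$. We write $\|\cdot\|_{k,B}$ for the $C^k$-norm over a closed ball $B\subset V$ centered at the origin, or over the saturation of $B$. A linear operator $L$ is \emph{tame} if, for some $r$ and all $k$ and $B$, one has $\|Lu\|_{k,B}\leq C_{k,B}\|u\|_{k+r,B}$.

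\begin{proposition}\label{p:reduced}
If $G$ is source-proper and $W_q=H^q(P_x)$, then $\Cd(A|_U)$ is homotopy equivalent to the complex
\[
\mathcal R^n=C^\infty(V,W_n\otimes\fk)^K\oplus C^\infty(V,W_{n-1}\otimes V)^K,\qquad(a,b)\mapsto(0,\varrho_{W_n}a).
\]
The equivalences and homotopies are tame and linear over invariant functions. In particular,
\[
\Hd^n(A|_U)\cong\ker\varrho_{W_n}\oplus\mathrm{coker}\,\varrho_{W_{n-1}}.
\]
\end{proposition}

\begin{proof}
The submersion $s:Q\to V$ is proper. Radial parallel transport for an invariant connection gives an equivariant trivialization $Q\cong P_x\times V$, so that $\Omega(F)=C^\infty(V,\Omega(P_x))$. Choose an invariant metric on $P_x$, and apply the harmonic projection and the Hodge homotopy $\kappa=d^*\Delta^{-1}$ at each point of $V$. They commute with $K$, with $\varrho$ and with derivatives along $V$. They are tame by the elliptic and Sobolev estimates. The homotopy $(a,b)\mapsto(-\kappa a,\kappa b)$ retracts $\mathcal C$ onto $\mathcal R$.
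\end{proof}

\subsection{Vanishing for proper groupoids}

When $G$ is only proper, the source map need not be locally trivial. We replace Hodge theory by the following lemma, a variant of the period criterion in \cite{Cr}.

\begin{lemma}\label{l:fibers}
Let $n\geq2$, and let $f:Q\to V$ be a surjective submersion whose fibers are connected and have $H^q=0$ for $0<q<n$. Put $F=\ker(df)$. Then $H^{n-1}(F)=0$. A closed form in $\Omega^n(F)$ is exact if it is exact on the fibers over a dense subset of $V$.
\end{lemma}

\begin{proof}
Let $\omega=f^!\R$ be the relative dualizing complex. For a sheaf $\mathcal S$ of real vector spaces on $V$, we have $f^!\mathcal S\cong f^{-1}\mathcal S\otimes\omega$, and Poincar\'e--Verdier duality \cite[Chapter III]{KS} gives
\[
R\Gamma(Q,f^{-1}\mathcal S)\cong R\Hom(Rf_!\omega,\mathcal S).
\]
The cohomology sheaf $\mathscr H_q$ of $Rf_!\omega$ in degree $-q$ has stalks $H_q(f^{-1}(v))$. Hence $\mathscr H_0$ is the constant sheaf $\R$, and $\mathscr H_q=0$ for $0<q<n$. Suppose that $H^p(V,\mathcal S)=0$ for $p>0$. The spectral sequence $\mathrm{Ext}^p(\mathscr H_q,\mathcal S)\Rightarrow H^{p+q}(Q,f^{-1}\mathcal S)$ then gives, naturally in $\mathcal S$,
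\[
H^{n-1}(Q,f^{-1}\mathcal S)=0,\qquad H^n(Q,f^{-1}\mathcal S)\cong\Hom(\mathscr H_n,\mathcal S).
\]
For the sheaf $\mathcal S=C^\infty_V$, the groups on the left are $H^{n-1}(F)$ and $H^n(F)$. Evaluation at $v$, a map from $C^\infty_V$ to a skyscraper sheaf, induces restriction to the fiber over $v$. So a class as in the statement corresponds to a homomorphism $\mathscr H_n\to C^\infty_V$ whose values are functions vanishing on a dense set. This homomorphism is zero.
\end{proof}

\begin{theorem}\label{t:proper}
Let $n\geq2$, and let $G$ be a proper Lie groupoid whose source fibers are connected and have $H^q=0$ for $0<q<n$. If $(H^n(P_x)\otimes\fg_x)^{G_x}=0$ for all $x$ in a dense subset of $M$, then $\Hd^n(A)=0$.
\end{theorem}

\begin{proof}
By Lemma \ref{l:local} and Proposition \ref{p:cone}, it suffices to show that $H^n(\mathcal C)=0$ for every slice. The set of points satisfying the hypothesis is saturated, so it meets $V$ in a dense set. Let $(a,b)$ be a cocycle. Then $a$ is closed and $\varrho a=-db$. The class of $a|_{P_v}$ in $H^n(P_v)\otimes\fk$ is invariant under $K_v=G_v$, and it is annihilated by $\xi\mapsto\xi v$. It therefore lies in $(H^n(P_v)\otimes\fg_v)^{G_v}$, and vanishes for a dense set of $v$.

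By Lemma \ref{l:fibers} and averaging over $K$, the form $a$ has an invariant primitive. After subtracting a coboundary we may assume that $a=0$. Then $b$ is closed of degree $n-1$, and it has an invariant primitive for the same reasons.
\end{proof}

\section{Rigidity}\label{s:rigid}

\subsection{Dividing by the anchor}

In the next two lemmas, $K$ is a compact Lie group and $V$, $W$ are finite dimensional orthogonal representations. We write $\varrho=\varrho_W$, and $B_R$ for the closed ball of radius $R$. The operator $\varrho$ raises the degree of homogeneous polynomials by one, and the homogeneous Taylor components of an equivariant map are equivariant.

\begin{lemma}\label{l:inj}
If $\varrho$ is injective, then $\|f\|_{k,B_R}\leq C_{k,R}\|\varrho f\|_{k+1,B_{2R}}$ for all $k$, $R$ and all equivariant $f$.
\end{lemma}

\begin{proof}
By scaling, we may take $R=1$. We argue by induction on $\dim V$, for all $K$ and $W$. If $V=0$, injectivity forces $f=0$. Otherwise, we first prove
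\begin{equation}\label{eq:sphere}
\sup_{|v|=1}|\nabla^kf(v)|\leq C\|\varrho f\|_{k+1,B_2}.
\end{equation}
Fix a unit vector $v$, and choose $K_v$-invariant decompositions
\[
\fk=\fk_v\oplus\fm,\qquad V=\fm v\oplus\R v\oplus V',
\]
the second one orthogonal. For small $\epsilon$, the set $S$ of points $\lambda v+y$, with $y\in V'$ and $|\lambda-1|,|y|<\epsilon$, is a slice for the action. Thus $K$-equivariant maps on $KS$ correspond to $K_v$-equivariant maps on $S$, with locally equivalent $C^k$-norms. Write $f|_S=f'+f''$ according to the decomposition of $\fk$. Then
\[
(\varrho f)(\lambda v+y)=f'\cdot y+f''\cdot(\lambda v+y),\qquad f'\cdot y\in W\otimes V'.
\]
For small $\epsilon$, the map $(\xi,y')\mapsto\xi(\lambda v+y)+y'$ is injective on $\fm\oplus V'$. Consequently $f''$ and $f'\cdot y$ are obtained from $\varrho f$ by multiplication with smooth matrix valued functions.

The operator associated with $(K_v,V',W)$ is injective. Indeed, a nonzero element of its kernel could be rescaled, cut off in $(\lambda,|y|)$ and extended equivariantly to a nonzero element of $\ker\varrho$. We apply the inductive hypothesis, with order $k-i$, to the maps $y\mapsto\partial_\lambda^if'(\lambda v+y)$ for $0\leq i\leq k$. This bounds $\nabla^kf$ near $v$, and \eqref{eq:sphere} follows by compactness.

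Now put $g=\varrho f$, and let $f_0$ be the Taylor polynomial of $f$ of degree $k-1$ at the origin, with $f_0=0$ if $k=0$. Then $\varrho f_0$ is the Taylor polynomial of $g$ of degree $k$. For $0<\mu\leq1$, the map $f_\mu(v)=(f-f_0)(\mu v)$ satisfies
\[
(\varrho f_\mu)(v)=\mu^{-1}(g-\varrho f_0)(\mu v),\qquad\text{so}\qquad\|\varrho f_\mu\|_{k+1,B_2}\leq C\mu^k\|g\|_{k+1,B_2}
\]
by Taylor's formula. On the other hand, $\nabla^kf_\mu(v)=\mu^k(\nabla^kf)(\mu v)$. Applying \eqref{eq:sphere} to $f_\mu$ bounds $\nabla^kf$ on the sphere of radius $\mu$, uniformly in $\mu$. The same argument applies to the derivatives of lower order.
\end{proof}

For the right inverse we use H\"ormander's division theorem \cite[Theorem 7.6.11]{Ho}. It says the following. Let $L$ be a matrix of polynomials on $\mathbb C^n$, and let $\phi$ be a plurisubharmonic function such that $|\phi(z)-\phi(z')|$ is bounded for $|z-z'|\leq1$. Then there are constants $N$ and $C$ such that, for every entire vector valued $u_0$, there is an entire $u$ with $Lu=Lu_0$ and
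\begin{equation}\label{eq:horm}
\int|u|^2e^{-\phi}(1+|z|^2)^{-N}\leq C\int|Lu_0|^2e^{-\phi}.
\end{equation}

\begin{lemma}\label{l:surj}
Suppose that every equivariant polynomial map $V\to W\otimes V$ is $\varrho$ of an equivariant polynomial map. Then $\varrho$ is surjective. Moreover, there are an integer $r$ and a linear right inverse $J$, defined on compactly supported equivariant maps, such that $\|Jg\|_{k,B_R}\leq C_{k,R}\|g\|_{C^{k+r}(V)}$ for all $k$ and $R$.
\end{lemma}

\begin{proof}
Let $n=\dim V$. Complexify all spaces, and put $\phi(z)=2|\mathrm{Im}\,z|+(n+1)\log(1+|z|^2)$. Let $\mathcal E$ be the space of equivariant entire maps $g$ with $\|g\|_{\mathcal E}^2=\int|g|^2e^{-\phi}<\infty$. Such a map is the locally uniform limit of its Taylor polynomials, which lie in the image of $\varrho$. By Cartan's theorem on the closedness of submodules and Theorem B \cite[Chapters VI and VII]{Ho}, we have $g=\varrho u_0$ with $u_0$ entire.

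Among the entire solutions of $\varrho u=g$, let $J_0g$ be the one that minimizes the left side of \eqref{eq:horm}. It depends linearly on $g$, being the solution orthogonal to the kernel of $\varrho$. It is equivariant by uniqueness. The estimate \eqref{eq:horm} and the Cauchy inequalities on unit balls give, with $N'=N+n+1$,
\[
|\nabla^k(J_0g)(v)|\leq C_k(1+|v|)^{N'}\|g\|_{\mathcal E}\qquad\text{for real }v.
\]

Let $g$ now be smooth, equivariant and compactly supported. Take a Littlewood--Paley decomposition $g=\sum_{j\geq0}g_j$ with radial multipliers. Each $g_j$ is equivariant, has Fourier transform supported in $B_{2^j}$, and satisfies $\|g_j\|_{C^0}\leq C_l2^{-jl}\|g\|_{C^l}$ for all $l$. By Bernstein's inequality, $\tilde g_j(z)=g_j(2^{-j}z)$ is entire and bounded by $C\|g_j\|_{C^0}e^{|\mathrm{Im}\,z|}$. Hence $\|\tilde g_j\|_{\mathcal E}\leq C\|g_j\|_{C^0}$. Put
\[
f_j(v)=2^j\,\mathrm{Re}\,(J_0\tilde g_j)(2^jv).
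\]
Then $\varrho f_j=g_j$ and $\|f_j\|_{k,B_R}\leq C_{k,R}2^{j(k+N'+1)}\|g_j\|_{C^0}$. So $Jg=\sum f_j$ has the required properties, with $r=N'+2$. Surjectivity on all equivariant maps follows by an invariant partition of unity.
\end{proof}

\begin{theorem}\label{t:criterion}
Let $G$ be source-proper. Then $\Hd^2(A)=0$ if and only if the following two conditions hold.
\begin{enumerate}
\item[a)] $(H^2(P_x)\otimes\fg_x)^{G_x}=0$ at every principal point $x$.
\item[b)] For every $x$, each $G_x$-equivariant polynomial map $N_x\to H^1(P_x)\otimes N_x$ has the form $v\mapsto f(v)\cdot v$, with $f:N_x\to H^1(P_x)\otimes\fg_x$ an equivariant polynomial map.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{l:local} and Proposition \ref{p:reduced}, $\Hd^2(A)=0$ if and only if $\varrho_{W_2}$ is injective and $\varrho_{W_1}$ is surjective on every slice. Surjectivity implies b) by taking Taylor components, and the converse is Lemma \ref{l:surj}.

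On a slice at a principal point we have $\varrho_{W_2}=0$, so injectivity gives a). Conversely, on any slice, an element $f$ of $\ker\varrho_{W_2}$ satisfies
\[
f(v)\in(W_2\otimes\fk_v)^{K_v}\cong(H^2(P_v)\otimes\fg_v)^{G_v}.
\]
Under a), it vanishes on the dense set of principal points.
\end{proof}

\begin{remark}
For the holonomy groupoid of a compact Hausdorff foliation of positive codimension, a) is empty and b) says that the generic leaf has $H^1=0$. This is the condition of \cite{dHF}.
\end{remark}

From now on, $\|\cdot\|_k$ is the $C^k$-norm on cochains supported in a fixed compact subset of $M$.

\begin{proposition}\label{p:homotopy}
Let $G$ be source-proper with $\Hd^2(A)=0$, and let $Y\subset M$ be compact. There are a compact set $Y'\supset Y$, an integer $r$, and a linear map $h$ from $2$-cochains supported in $Y$ to $1$-cochains supported in $Y'$, such that for all $k$
\[
\|h\gamma\|_k\leq C_k\|\gamma\|_{k+r},\qquad\|\gamma-\delta h\gamma\|_k\leq C_k\|\delta\gamma\|_{k+r}.
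\]
\end{proposition}

\begin{proof}
Invariant functions commute with $\delta$. Using a finite invariant partition of unity, we may therefore assume that $Y$ is the saturation of a ball in a slice. Let $\alpha:\Cd(A|_U)\to\mathcal R$ and $\beta:\mathcal R\to\Cd(A|_U)$ be the maps of Proposition \ref{p:reduced}, with $1-\beta\alpha=\delta\kappa+\kappa\delta$. Here $\varrho_{W_2}$ is injective, and $\varrho_{W_1}$ satisfies the hypothesis of Lemma \ref{l:surj}.

Write $\alpha\gamma=(a,b)$. Both components are supported in the ball. Choose an invariant function $\psi$ with compact support in $U$ and equal to $1$ on $Y$, and set
\[
h\gamma=\psi\,\bigl(\kappa\gamma+\beta(Jb,0)\bigr).
\]
The first estimate follows from Lemma \ref{l:surj}. Since $\delta\beta(Jb,0)=\beta(0,b)$, we have
\[
\gamma-\delta h\gamma=\psi\,\bigl(\kappa\delta\gamma+\beta(a,0)\bigr).
\]
Finally $(0,\varrho_{W_2}a)=\alpha(\delta\gamma)$, so Lemma \ref{l:inj} bounds $a$ in terms of $\delta\gamma$. This gives the second estimate.
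\end{proof}

\subsection{A rigidity theorem}

We use three standard estimates; see \cite{Ham,Ma}. The first is the interpolation inequality
\[
\|u\|_l\leq C\|u\|_0^{1-l/k}\|u\|_k^{l/k},\qquad0\leq l\leq k.
\]
The second concerns smoothing operators $S_T$, $T\geq1$. They take sections supported in a compact set to sections supported in a given compact neighborhood of it, and
\[
\|S_Tu\|_{k+l}\leq CT^l\|u\|_k,\qquad\|u-S_Tu\|_k\leq CT^{-l}\|u\|_{k+l}.
\]
The third is the bound
\begin{equation}\label{eq:flow}
\|(\Phi_D^\lambda)^*u\|_k\leq C_k\bigl(\|u\|_k+\|D\|_{k+1}\|u\|_0\bigr)\qquad\text{for }\|D\|_1\leq1,\ 0\leq\lambda\leq1.
\end{equation}
To see it, note that $u_\lambda=(\Phi^\lambda_D)^*u$ solves the transport equation $\partial_\lambda u_\lambda=[D,u_\lambda]$. Its right side is the derivative of $u_\lambda$ along the symbol of $D$, plus a term bilinear in $u_\lambda$ and the $1$-jet of $D$. Differentiating $k$ times, interpolating and applying Gr\"onwall's inequality gives \eqref{eq:flow}.

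\begin{theorem}\label{t:rigid}
Let $A$ be the Lie algebroid of a source-proper Lie groupoid $G$, and suppose that $\Hd^2(A)=0$. Let $Z\subset M$ be compact and saturated, and let $U$ be an open neighborhood of $Z$. There is an integer $p$ with the following property. For every Lie algebroid structure $m'$ on $A|_U$ that is sufficiently close to $m$ in the compact-open $C^p$-topology, there is a compactly supported automorphism $\Phi$ of the vector bundle $A|_U$ such that
\[
\Phi^*m'=m\quad\text{on a neighborhood of }Z.
\]
One can take $\Phi$ arbitrarily $C^1$-close to the identity if $m'$ is close enough to $m$.

In particular, if $G$ is compact and $\Hd^2(A)=0$, then $A$ is rigid. In this case every smooth deformation of $A$ is also smoothly trivial for small values of the parameter.
\end{theorem}

\begin{proof}
The saturation of a closed set is closed, so we may shrink $U$ to a saturated set. By Lemma \ref{l:local}, we may then assume that $U=M$. Choose a compactly supported invariant function $\tau:M\to[0,1]$ equal to $1$ on $Z$. Apply Proposition \ref{p:homotopy} to $Y=\supp\tau$. All cochains that we estimate will be supported in a fixed compact neighborhood $Y''$ of $Y'$.

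Put $c_j=\frac12-2^{-j-2}$. Composing $\tau$ with rescaled step functions gives invariant functions $\chi_j$ with
\[
\supp\chi_j\subset\{\tau\geq c_j\},\qquad\chi_j=1\text{ on }\{\tau\geq c_j+2^{-j-4}\},\qquad\|\chi_j\|_k\leq C_k2^{jk}.
\]
Fix the numbers
\[
e=r+2,\qquad a=2e+2,\qquad p=2e(a+4),\qquad T_j=T_0^{(3/2)^j},
\]
where $T_0$ will be large. Constants below do not depend on $j$, $T_0$ or $m'$. We use repeatedly that, given $C$, one has $C2^{jp}\leq T_j^{1/2}$ for all $j$ once $T_0$ is large enough.

Let $m_0=m'$. Let $u_0$ be the product of $m'-m$ with a fixed function supported in $Y''$ and equal to $1$ near $Y$. We assume that $\|u_0\|_p\leq T_0^{-4}$, and define recursively
\[
\gamma_j=\chi_ju_j,\qquad D_j=S_{T_j}h\gamma_j,\qquad\Phi_j=\Phi^1_{D_j},
\]
\[
m_{j+1}=\Phi_j^*m_j,\qquad u_{j+1}=\Phi_j^*(m+\gamma_j)-m.
\]
Each $m_j$ is a Lie algebroid structure. We claim that for all $j$
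\begin{equation}\label{eq:ind}
m_j=m+u_j\ \text{ near }\{\tau\geq c_j\},\qquad\|u_j\|_0\leq T_j^{-4},\qquad\|u_j\|_p\leq T_j^{a}.
\end{equation}
This holds for $j=0$. Assume it for $j$. Interpolation gives
\begin{equation}\label{eq:mid}
\|u_j\|_e\leq CT_j^{-4+(a+4)e/p}=CT_j^{-7/2}.
\end{equation}
Hence $\|\gamma_j\|_e$ and $\|D_j\|_2$ are at most $T_j^{-3}$. In particular \eqref{eq:flow} applies, and the base map of $\Phi_j$ changes $\tau$ by less than $2^{-j-4}$. It therefore sends $\{\tau\geq c_{j+1}\}$ into the open set $\{\tau>c_j+2^{-j-4}\}$, on which $m_j=m+\gamma_j$. This proves the first assertion of \eqref{eq:ind} for $j+1$.

For the high norms we use $[D_j,m]=-\delta D_j$ to write
\[
u_{j+1}=\Phi_j^*\gamma_j-\int_0^1(\Phi^\lambda_{D_j})^*\delta D_j\,d\lambda .
\]
For $k\geq e$ we have $\|D_j\|_{k+1}\leq C_kT_j^{r+1}\|h\gamma_j\|_{k-r}\leq C_kT_j^e\|\gamma_j\|_k$. So \eqref{eq:flow} gives
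\begin{equation}\label{eq:high}
\|u_{j+1}\|_k\leq C_k\bigl(\|\gamma_j\|_k+\|D_j\|_{k+1}\bigr)\leq C_k2^{jk}T_j^e\|u_j\|_k .
\end{equation}
For $k=p$ this is at most $T_j^{1+e+a}=T_{j+1}^a$, as required.

For the low norm we expand one order further:
\[
u_{j+1}=(\gamma_j-\delta h\gamma_j)+\delta(1-S_{T_j})h\gamma_j+\int_0^1(\Phi^\lambda_{D_j})^*\bigl[D_j,\gamma_j-(1-\lambda)\delta D_j\bigr]\,d\lambda .
\]
Near $\supp\chi_j$, the equation $[m_j,m_j]=0$ reads $\delta u_j=-\frac12[u_j,u_j]$. Since $\chi_j$ is invariant,
\[
\delta\gamma_j=-\tfrac12\chi_j[u_j,u_j]
\]
everywhere. By Proposition \ref{p:homotopy}, the $C^0$-norm of the first term is at most $C2^{jr}\|u_j\|_{e}^2$. That of the second is at most $CT_j^{e-p}\|\gamma_j\|_p$, and that of the third is at most $C\|\gamma_j\|_e^2$. Using \eqref{eq:mid} and $p-e-a\geq7$, we obtain
\[
\|u_{j+1}\|_0\leq C2^{jp}\bigl(\|u_j\|_e^2+T_j^{e-p}\|u_j\|_p\bigr)\leq C2^{jp}T_j^{-7}\leq T_j^{-6}=T_{j+1}^{-4}.
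\]
This completes the proof of \eqref{eq:ind}.

Now fix any $k\geq e$. For large $j$ we have $C_k2^{jk}\leq T_j$, so \eqref{eq:high} shows that $T_j^{-a}\|u_j\|_k$ is eventually nonincreasing, hence bounded. Interpolating with the $C^0$-bound and taking $k$ large, we find that $T_j^3\|u_j\|_l$ is bounded for every $l$. Therefore $u_j\to0$ in $C^\infty$, and $T_j^2\|D_j\|_l$ is bounded for every $l$.

Run the flow of $D_j$ during the time interval $[1-2^{-j},1-2^{-j-1}]$, with a speed given by a rescaled bump function. By the decay just proved, the resulting time-dependent derivation is smooth on $[0,1]$. Hence $\Phi_0\circ\cdots\circ\Phi_j$ converges in $C^\infty$ to an automorphism $\Phi$ supported in $Y''$. Its $C^1$-distance from the identity is at most $C\sum\|D_j\|_1\leq C\sum T_j^{-3}$. Passing to the limit in \eqref{eq:ind} gives $\Phi^*m'=m$ on $\{\tau>\frac12\}$.

If $G$ is compact, we take $Z=M$ and obtain rigidity. For a smooth deformation $(m^\epsilon)$ with $m^0=m$, apply the same iteration to the family $m^{\epsilon\sin\vartheta}$, with $\vartheta\in S^1$ and $\epsilon$ small, taking norms and smoothing operators on $M\times S^1$. The estimates of Proposition \ref{p:homotopy} persist, since $h$ and $\delta$ are continuous, linear and independent of $\vartheta$. We obtain a smooth family $\Phi^{(\vartheta)}$ which pulls $m^{\epsilon\sin\vartheta}$ back to $m$. Then $\Phi^{(\vartheta)}\circ(\Phi^{(0)})^{-1}$ trivializes the deformation near $\vartheta=0$.
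\end{proof}

As an application we consider Weinstein's linearization problem \cite{We} around a leaf. Let $A$ be any Lie algebroid, not assumed to be integrable, and let $L$ be a compact leaf. The \emph{linear model} is the action Lie algebroid of $A|_L$ on the normal bundle $\nu(L)$. Suppose that $A|_L=TP/K$ for a principal $K$-bundle $P$ which is compact, connected and simply connected. Then the normal representation integrates, so that $\nu(L)=(P\times V)/K$ for a representation $V$ of $K$.

\begin{corollary}
In this situation, suppose that $(H^2(P)\otimes\fk_v)^{K_v}=0$ for the points $v$ on principal orbits of $V$. Then $A$ and its linear model are isomorphic on neighborhoods of $L$, by an isomorphism that maps $L$ to $L$.
\end{corollary}

\begin{proof}
The linear model $m_{\mathrm{lin}}$ is integrated by the source-proper groupoid $(P\times P\times V)/K$, whose source fibers are copies of $P$. By Theorem \ref{t:criterion}, its second deformation cohomology vanishes.

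Identify a tubular neighborhood of $L$ with $\nu(L)$, and the vector bundle $A$ over it with the pull-back of $A|_L$. Multiplication by $\epsilon$ on $\nu(L)$ lifts to a bundle automorphism $\mu_\epsilon$. Since the anchor is tangent to $L$, we have $\mu_\epsilon^*m\to m_{\mathrm{lin}}$ in $C^\infty$ on compact sets as $\epsilon\to0$. For small $\epsilon$, Theorem \ref{t:rigid} gives $\Phi^*\mu_\epsilon^*m=m_{\mathrm{lin}}$ near the closed unit disc bundle, with $\Phi$ close to the identity.

The preimage of $L$ is a leaf $(P\times Kv)/K$ of the linear model. It is $C^1$-close to $L$, so it projects diffeomorphically onto $L$. Hence $v$ is fixed by $K$. Composing with translation by $v$, which is an automorphism of the linear model, gives the required isomorphism.
\end{proof}

\subsection{The converse}

We now ask whether a rigid Lie algebroid must have $\Hd^2=0$. For arbitrary compact groupoids the answer is no. The example below rests on the commutator obstruction to deforming a flat connection, as in \cite{GM}.

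\begin{proposition}
There is a compact transitive Lie groupoid with connected source fibers whose Lie algebroid is rigid and has $\Hd^2\cong\R$.
\end{proposition}

\begin{proof}
Let $\Gamma\subset O(3)$ be the group of signed permutation matrices. It acts on $\fz=\R^3$, and by conjugation on $W=\mathfrak{so}(3)$ and on the lattice $\Lambda\subset W$ of integer matrices. Embed $\Gamma$ in $SU(4)$. It then acts freely on $B=(W/\Lambda)\times SU(4)$, by left translation on the second factor. Put
\[
M=B/\Gamma,\qquad G=(B\times B\times\fz/\Z^3)/\Gamma,
\]
the quotient of the product of a pair groupoid and a torus. Then $\pi_1(M)=\Lambda\rtimes\Gamma$, and $A=TM\ltimes\fz_M$, where $\fz_M$ is the flat bundle associated with $\fz$.

The source fiber is $B\times\fz/\Z^3$ and the slices are points. The element $-1\in\Gamma$ acts trivially on $W$ and by $-1$ on $\fz$. Proposition \ref{p:reduced} therefore gives
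\[
\Hd^2(A)\cong\bigl(\Lambda^2(W\oplus\fz)^*\otimes\fz\bigr)^\Gamma\cong\Hom_\Gamma(W,\mathfrak{gl}_3).
\]
The representation $W$ is absolutely irreducible. It does not occur in the diagonal matrices, on which sign changes act trivially. It is not isomorphic to the off-diagonal symmetric matrices, as the trace of a transposition shows. So $\Hom_\Gamma(W,\mathfrak{gl}_3)$ is spanned by the inclusion.

Let $m'$ be close to $m$. Its anchor is surjective, and after a small automorphism of the vector bundle we may assume that it equals the anchor of $m$. Then $m'$ consists of a fiberwise bracket on $\fz_M$, a connection $\nabla'$ that preserves this bracket and is close to the original connection, and a $\fz_M$-valued $2$-form $\omega'$. The curvature of $\nabla'$ is $\ad(\omega')$, and $d_{\nabla'}\omega'=0$.

The holonomy of $\nabla'$ along a fixed loop representing $-1$ is close to $-\id$. It therefore has no nonzero fixed vector in $\Lambda^2\fz^*\otimes\fz$. So the fiberwise bracket is zero and $\nabla'$ is flat. Since $\Gamma$ is finite, a small conjugation makes the holonomy representation standard on $\Gamma$. Its logarithms on the standard basis of $\Lambda$, which $\Gamma$ permutes up to sign, define an element of $\Hom_\Gamma(W,\mathfrak{gl}_3)$ with commutative image. This element is zero, because $\mathfrak{so}(3)$ is not abelian. Hence $\nabla'$ is isomorphic to the original connection. Finally, $\omega'$ is exact because $H^2(M,\fz_M)=(\Lambda^2W^*\otimes\fz)^\Gamma=0$, and it can be removed by changing the splitting of the anchor.
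\end{proof}

For simply connected source fibers the converse does hold. The proof uses the monodromy obstruction to integrability \cite{CF}, in its elementary abelian form.

\begin{theorem}\label{t:converse}
Let $A$ be the Lie algebroid of a compact Lie groupoid $G$ whose source fibers are connected and simply connected. The following are equivalent.
\begin{enumerate}
\item $A$ is rigid.
\item All Lie algebroid structures in some $C^\infty$-neighborhood of $m$ are integrable.
\item Condition \eqref{eq:cond} holds at every principal point.
\item $\Hd^2(A)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{t:criterion} gives $3\Rightarrow4$, Theorem \ref{t:rigid} gives $4\Rightarrow1$, and $1\Rightarrow2$ is clear. Suppose that \eqref{eq:cond} fails at a principal point $x$. We construct non-integrable structures converging to $m$.

Put $P=P_x$ and $K=G_x$. Let $K^0$ be the identity component, $\fz$ the center of $\fk$, and $B=P/K^0$. Then $B$ is the universal cover of the orbit $O=P/K$. Since $\pi_2(K^0)=0$, the homotopy sequence and the Hurewicz theorem give an exact sequence
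\[
0\to H_2(P;\Z)\to H_2(B;\Z)\to\pi_1(K^0)\to0.
\]
In particular $H^2(B)\to H^2(P)$ is onto. The group $K^0$ acts trivially on $H^2(P)$, so $(H^2(P)\otimes\fk)^K=(H^2(P)\otimes\fz)^{K/K^0}$. Averaging over $K/K^0$, we find a closed invariant form $\omega\in\Omega^2(B,\fz)$ and a class $c_0\in H_2(P;\Z)$ with $\int_{c_0}\omega\neq0$. We view $\omega$ as a form on $O$ with values in the centers of the isotropy algebras.

As $K$ acts trivially on the slice $V$ at $x$, the Lie algebroid over its saturation is the product family $(TP/K)\times V$. Choose a compactly supported function $\chi$ on $V$ with $\chi(0)=1$. Keep the anchor and put
\[
[\alpha,\beta]_\epsilon=[\alpha,\beta]+\epsilon\,\chi\,\omega(\rho\alpha,\rho\beta).
\]
The Jacobi identity holds because $\chi$ is invariant and $\omega$ is closed with values in the center of $\ker\rho$. This defines Lie algebroids $A_\epsilon$ over $M$.

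Restrict $A_\epsilon$ to $O$, lift it to $B$, and divide by the derived ideal of the isotropy bundle. The result is $TB\oplus\fz$, with bracket twisted by $\omega_0+\epsilon\omega$. Here $\omega_0$ is, up to sign, a curvature form of the torus bundle $P/[K^0,K^0]$.

Suppose that $A_\epsilon$ is integrable. Then its lift to $B$ is the Atiyah algebroid of a principal bundle whose structure group $K'$ is connected, with Lie algebra $\fk$. The subgroup $[K',K']$ is compact, since its Lie algebra is compact semisimple. Dividing by it shows that $\omega_0+\epsilon\omega$ is, up to sign, a curvature form of a principal $\fz/\Lambda'$-bundle, with $\Lambda'$ discrete. So the periods of $\omega_0+\epsilon\omega$ on $H_2(B;\Z)$ form a discrete group.

By the exact sequence above, the periods of $\omega_0$ span $\fz$, and $\int_{c_0}\omega_0=0$. Choose $c_1,\dots,c_l\in H_2(B;\Z)$ whose $\omega_0$-periods are a basis of $\fz$. For small $\epsilon$, their periods for $\omega_0+\epsilon\omega$ are still a basis, and we can write
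\[
\int_{c_0}(\omega_0+\epsilon\omega)=\epsilon\int_{c_0}\omega=\sum_{i=1}^l\lambda_i(\epsilon)\int_{c_i}(\omega_0+\epsilon\omega).
\]
The $\lambda_i$ are rational functions of $\epsilon$ that vanish at $0$, and at least one of them is nonconstant. It takes rational values at only countably many $\epsilon$. For every other small $\epsilon$ the period group is not discrete, and $A_\epsilon$ is not integrable.
\end{proof}

\end{document}
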